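# Exponential growth of derivatives near spherical equilibria of the gravitational Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smooth compactly supported solutions of the three-dimensional gravitational Vlasov–Poisson system are global, and its classical spherical equilibria are orbitally stable. Phase mixing in a spherical potential makes derivatives grow polynomially in time. We prove that the self-consistent dynamics can create small scales much faster. Arbitrarily close to every compactly supported isotropic equilibrium, including the King models and the polytropes, we construct solutions whose gradient grows exponentially in $L^1$. The initial perturbation is small in $C^m$ whenever the equilibrium is $C^m$, and it stays uniformly small for all time. The main step is a construction of nearly spherical steady states whose orbits contain a Smale horseshoe.

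## 1 Introduction

For many Hamiltonian transport equations, global regularity was settled long ago, while the rate at which smooth solutions can develop small scales remains unknown. The best studied example is the 2D Euler equation. There, Denisov [D] obtained superlinear growth of the vorticity gradient on the torus, and Zlatoš [Z] obtained exponential growth for $C^{1,\alpha}$ data. Kiselev and Šverák [KS] obtained double exponential growth in a disk. In this paper we consider the same question for the basic equation of stellar dynamics.

#### The Vlasov–Poisson system and its spherical equilibria

The gravitational Vlasov–Poisson system for a phase space density $f(t,x,v)\ge 0$, with $x,v\in\mathbb R^3$, is
$$
\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad U=\mathcal N\rho,\qquad \rho=\int f\,dv, \tag{1.1}
$$
where
$$
\mathcal N\sigma(x):=\int\left(\frac1{|y|}-\frac1{|x-y|}\right)\sigma(y)\,dy .
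$$
Thus $\Delta U=4\pi\rho$, and the additive constant in the potential is fixed by $U(t,0)=0$. Global existence of classical solutions is due to Pfaffelmoser [Pf] and to Lions and Perthame [LP].

An *isotropic model* is a compactly supported steady state
$$
f_*(x,v)=\phi\left(\tfrac12|v|^2+U_*(x)\right)
$$
with a radial potential $U_*$. Here $\phi\in C(\mathbb R)$ is positive and smooth on $(-\infty,E_0)$ and vanishes on $[E_0,\infty)$, for some $E_0>0$. The standard examples are the King models $\phi(E)=(e^{E_0-E}-1)_+$ and the polytropes $\phi(E)=(E_0-E)_+^k$ with $0<k<\frac72$; see [BT].

There are also examples with $\phi\in C^\infty(\mathbb R)$. Indeed, the radial ODE for $U_*$ depends continuously on $\phi$, and $U_*$ crosses the level $E_0$ transversally. Hence a polytropic profile can be smoothed near $E_0$ without losing compact support.

Isotropic models with decreasing $\phi$ are orbitally stable; see Guo and Rein [GR] and Lemou, Méhats, and Raphaël [LMR]. These results do not control derivatives of $f$.

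#### Phase mixing and chaotic mixing

Where the long time behavior of (1.1) or of its close relatives is understood, derivatives of $f$ grow at most polynomially. This is the case for small data [IPWW] and for Landau damping on the torus [MV]. The orbits in those problems are asymptotically integrable, and small scales come from shear. The recent work on damping near gravitating equilibria, such as [HRSS, CL], also concerns integrable backgrounds.

Lower bounds have been studied in one space dimension by Tae. He proved filamentation and growth of $\|\nabla f\|_{L^1}$ near stable periodic equilibria [T1], and gradient growth in the presence of a concentrated ion background [T2].

Astrophysicists have long expected a faster, exponential process, called chaotic mixing [MeV, N]. Numerical evidence for chaotic orbits in axisymmetric potentials goes back to Hénon and Heiles [HH], and such orbits have also been observed in self-consistent models; see the discussion in [Kan]. However, we are not aware of a proof that the derivatives of a smooth compactly supported solution of (1.1) can grow faster than every power of $t$.

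#### The main results

We show that exponential growth occurs, and that it occurs arbitrarily close to each isotropic model.

**Theorem 1.1.** *Let $f_*$ be an isotropic model with $\phi\in C^m(\mathbb R)$ for some integer $m\ge0$, and let $\delta>0$. Then (1.1) has a global solution $f\ge0$, supported in a fixed compact subset of $\mathbb R^6$, such that*
$$
\|f(0)-f_*\|_{C^m(\mathbb R^6)}<\delta,\qquad \sup_{t\ge0}\|f(t)-f_*\|_{L^\infty(\mathbb R^6)}<\delta, \tag{1.2}
$$
*and*
$$
\int_K|\nabla_{x,v}f(t)|\,dx\,dv\ge ce^{\lambda t}\qquad\text{for all large }t. \tag{1.3}
$$
*Here $c,\lambda>0$, and $K$ is a compact set near which $f(t)$ is smooth for every $t$. If $\phi\in C^\infty(\mathbb R)$, then $f$ is $C^\infty$.*

The solution is classical when $m\ge1$. When $m=0$, it is continuous and constant along the characteristics of its $C^2$ potential.

By Hölder's inequality, (1.3) gives exponential growth of every $W^{k,p}$ norm with $k\ge1$ and $1\le p\le\infty$. In particular, no stability theorem for an isotropic model which allows non-spherical perturbations can yield polynomial bounds on derivatives, however many derivatives of the data are assumed small.

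Our solutions are special: their spatial density does not depend on time. We do not claim that (1.3) holds for an open set of data, and we give no lower bound on $\lambda$ in terms of $\delta$.

Theorem 1.1 rests on the following result. We write $\ell:=x_1v_2-x_2v_1$.

**Theorem 1.2.** *Let $f_*,m,\delta$ be as in Theorem 1.1. There is a nonnegative, compactly supported, axisymmetric steady state*
$$
f_1=F(E,\ell),\qquad E=\tfrac12|v|^2+U(x),
$$
*with $\|f_1-f_*\|_{C^m}<\delta$, which is positive exactly where $E<E_0$ and has the following property. For some $E_1\in(0,E_0)$ and $\ell_1>0$, the motion in the meridional plane with $(E,\ell)=(E_1,\ell_1)$ has a hyperbolic periodic orbit with a transverse homoclinic orbit.*

Let us describe how the two theorems are connected. An axisymmetric function which is odd in the azimuthal velocity carries no spatial density. This fact was used by Lynden-Bell [LB1] to produce rotating steady states. We apply it to a perturbation which is not a function of the integrals of motion. Such a perturbation is transported by the flow of $f_1$ without any feedback, and the horseshoe stretches it exponentially.

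The difficulty in Theorem 1.2 is that we cannot prescribe the potential. We can only change the function $F$ of two variables, by an amount small in $C^m$, and must then solve a nonlinear elliptic equation. Axisymmetric steady states near spherical ones were constructed in this way by Rein [R]; see also Strauss and Wu [SW].

We show that the first variations of the potential obtained by this procedure approximate every localized function with the right symmetry. We then make two successive deformations, analyzed by the Poincaré–Melnikov method [Me]. The first turns a resonant torus into a chain of islands, and the second splits the separatrices of this chain.

Below, $c$ and $C$ are positive constants whose values may differ between occurrences.

## 2 Axisymmetric steady states

In this section we construct steady states near $f_*$ and determine how much freedom we have in their potentials.

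#### The definition of admissible pairs

We use cylindrical coordinates $(r,\vartheta,z)$, so that $\ell=rv_\vartheta$. A function of $x$ is called *symmetric* if it depends only on $(r,|z|)$.

The potential $U_*$ is strictly increasing in $|x|$. Define $R$ by $U_*(R)=E_0$, let $B:=B(0,R+1)$, and let $X$ be the space of symmetric functions in $C(\bar B)$. Elements of $X$ are extended by zero when $\mathcal N$ is applied to them. Then $\mathcal N$ is bounded from $X$ to $C^1(\bar B)$ and to $L^\infty(\mathbb R^3)$, so it is compact on $X$.

Let $\mathcal P$ be the space of finite sums
$$
\psi(E,\ell)=\sum_{b\ge 0}\chi_b(E)\,\ell^{2b},\qquad \chi_b\in C_c^\infty((-\infty,E_0)).
$$
For $F$ in $\mathcal P$ or in $\phi+\mathcal P$, set
$$
G_F(r,u):=\int F\left(\tfrac12|v|^2+u,\;rv_\vartheta\right)dv .
$$
The function $h:=G_\phi$ satisfies
$$
h(u)=4\sqrt2\,\pi\int_0^\infty\phi(u+e)e^{1/2}\,de,\qquad h'(u)=-2\sqrt2\,\pi\int_0^\infty\phi(u+e)e^{-1/2}\,de .
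$$
Hence $h\in C^{m+1}(\mathbb R)$, and on $(-\infty,E_0)$ the function $h$ is smooth with $h'<0$.

For $\psi=\chi(E)\ell^{2b}$ we have
$$
G_\psi(r,u)=c_b\,r^{2b}\int_0^\infty\chi(u+e)e^{b+1/2}\,de,\qquad c_b>0 .
$$
We invert this Abel transform, as is customary in the construction of two-integral models [Fr, LB2]. If $k\in C^\infty(\mathbb R)$ vanishes near $[E_0,\infty)$, then a constant multiple of
$$
\chi(u)=\int_0^\infty k^{(b+2)}(u+e)e^{-1/2}\,de
$$
gives $G_\psi=r^{2b}k(u)$. Cutting $\chi$ off below $-2$ does not affect the values of $G_\psi$ for $u\ge-1$. Therefore, if $k_0,\dots,k_n\in C^\infty(\mathbb R)$ vanish near $[E_0,\infty)$, there is $\psi\in\mathcal P$ with
$$
G_\psi(r,u)=\sum_{b=0}^n r^{2b}k_b(u)\qquad\text{for }u\ge-1. \tag{2.1}
$$

**Definition 2.1.** Let $F\in\phi+\mathcal P$, and let $U$ be a symmetric continuous solution of
$$
U=\mathcal N\left[\mathbf 1_B\,G_F(r,U)\right]. \tag{2.2}
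$$
The pair $(F,U)$ is *admissible* if the following hold.

(i) $\inf U>-1$ and $\inf_{|x|\ge R+1/2}U>E_0$.

(ii) $F(E,\ell)>0$ at each point of $\mathbb R^6$ where $E=\frac12|v|^2+U(x)<E_0$.

(iii) $\partial_zU/z\ge c>0$ in $B\setminus\{z=0\}$.

(iv) The operator $\mathcal Tw:=w-\mathcal N[\partial_uG_F(r,U)\,w]$ is invertible on $X$.

For an admissible pair, $G_F(r,U)$ vanishes for $|x|\ge R+\frac12$. Since $E$ and $\ell$ are conserved along characteristics, $F(E,\ell)$ is a nonnegative compactly supported steady state with potential $U$. Elliptic regularity gives $U\in C^{m+2}$, and $U$ is smooth on
$$
D:=\{U<E_0\}.
$$

**Lemma 2.2.** *The pair $(\phi,U_*)$ is admissible.*

*Proof.* Properties (i) and (ii) are clear, and (iii) follows from $\partial_zU_*/z=U_*'(|x|)/|x|$. By compactness of $\mathcal N$, for (iv) it suffices to show that $\mathcal T$ is injective.

Let $\mathcal Tw=0$, and extend $w$ to $\mathbb R^3$ by $w=\mathcal N[h'(U_*)w]$. Then $w$ is bounded and $C^1$, with $w(0)=0$ and $\Delta w=4\pi h'(U_*)w$. Expand $w$ in Legendre polynomials, with coefficients $w_l(\varrho)$, where $\varrho=|x|$. Only even $l$ occur, and
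$$
(\varrho^2w_l')'-l(l+1)w_l=4\pi\varrho^2h'(U_*)w_l .
$$
The coefficient $w_0$ is regular at the origin and vanishes there, so $w_0\equiv0$ by Gronwall's inequality.

For $l\ge2$ we use the usual comparison with the translation mode. The function $a:=U_*'$ is positive for $\varrho>0$ and solves the same ODE with $l=1$. Writing $w_l=ak$, we get
$$
(\varrho^2a^2k')'=(l(l+1)-2)a^2k .
$$
Multiply this by $k$ and integrate over $(0,\infty)$. The boundary term is $\varrho^2(w_lw_l'-w_l^2a'/a)$. It vanishes at both ends, because $a'/a=O(1/\varrho)$ there and $w_l$ is a constant multiple of $\varrho^{-l-1}$ for $\varrho>R$. Thus
$$
\int_0^\infty\varrho^2a^2(k')^2\,d\varrho+(l(l+1)-2)\int_0^\infty w_l^2\,d\varrho=0,
$$
and $w_l\equiv0$. $\square$

#### Deformations of admissible pairs

**Lemma 2.3.** *Let $(F,U)$ be admissible and let $\psi\in\mathcal P$. For small $|s|$ there are admissible pairs $(F+s\psi,U_s)$ with $U_0=U$. The corresponding steady states depend continuously on $s$ in $C^m(\mathbb R^6)$. For each $k$ and each compact $D'\subset D$, the map $s\mapsto U_s$ is $C^1$ near $s=0$ with values in $C^k(D')$, and*
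$$
\partial_sU_s|_{s=0}=\mathcal T^{-1}\mathcal N[G_\psi(r,U)]. \tag{2.3}
$$

*Proof.* The function $G_{F+s\psi}$ is $C^1$. By (iv), the implicit function theorem gives a $C^1$ curve of solutions $U_s\in X$ of (2.2), and (2.3) holds.

Formula (2.2) extends $U_s$ to $\mathbb R^3$, with $U_s\to U$ uniformly as $s\to0$. Hence (i) persists, and the densities are supported in $\bar B(0,R+\frac12)$. The operator $\mathcal N$ gains a derivative and $G_{F+s\psi}\in C^{m+1}$, so iterating (2.2) shows that $U_s$ is continuous in $s$ with values in $C^{m+2}(\bar B)$. This gives continuity of the steady states in $C^m$.

It also gives (iii), because
$$
\frac{\partial_zU_s}{z}=\int_0^1\partial_z^2U_s(r,\tau z)\,d\tau .
$$
Property (iv) is open. For (ii), note that $F+s\psi=\phi$ when $E$ is close to $E_0$, while $F(E,\ell)$ has a positive minimum on each set $\{E\le E'\}$ with $E'<E_0$.

Finally, $G_{F+s\psi}$ is smooth for $u<E_0$. Interior Schauder estimates for $U_s$ and its difference quotients in $s$ give the claim about $C^k(D')$. $\square$

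We denote by $\mathcal W=\mathcal W(F,U)$ the linear space of all first variations (2.3), with $\psi\in\mathcal P$. The next lemma shows that this space is large.

**Lemma 2.4.** *(a) Let $(F,U)$ be admissible, and let $V\in C_c^\infty(D)$ be symmetric with $V(0)=0$. Then $V$ lies in the closure of $\mathcal W(F,U)$ in $C^1(\bar B)$.*

*(b) If $k\in C_c^\infty((0,R))$ and $p$ is an even positive integer, then $V=k(|x|)z^p$ belongs to $\mathcal W(\phi,U_*)$.*

*Proof.* (a) We have $V=\mathcal N[\Delta V/4\pi]$. Hence $\mathcal TV=\mathcal N\sigma$, where
$$
\sigma:=\frac{\Delta V}{4\pi}-\partial_uG_F(r,U)\,V
$$
is symmetric and compactly supported in $D$.

By (iii), the map $(r,z)\mapsto(r^2,U)$ is injective on the part of $\bar B$ with $z\ge0$. By the Stone–Weierstrass theorem, $\sigma$ is therefore a uniform limit of polynomials in $(r^2,U)$. Multiply these polynomials by $\beta(U)$, where $\beta$ is smooth and vanishes near $[E_0,\infty)$, and $\beta(U)=1$ on the support of $\sigma$. By (2.1), we obtain $\psi_n\in\mathcal P$ with $\sigma_n:=G_{\psi_n}(r,U)\to\sigma$ in $X$.

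It follows that $w_n:=\mathcal T^{-1}\mathcal N\sigma_n\to V$ in $X$. The identity
$$
w_n-V=\mathcal N\left[\sigma_n-\sigma+\partial_uG_F(r,U)(w_n-V)\right]
$$
upgrades this to convergence in $C^1(\bar B)$.

(b) Since $z^2=|x|^2-r^2$, the function $V$ is a finite sum of terms $r^{2b}k_b(|x|)$ with $k_b\in C_c^\infty((0,R))$. This class is preserved by $\Delta$ and by multiplication by $h'(U_*)$, so it contains $\sigma$. Each $k_b(|x|)$ is a $C_c^\infty((0,E_0))$ function of $U_*$. Hence (2.1) gives $\sigma=G_\psi(r,U_*)$ for some $\psi\in\mathcal P$. $\square$

## 3 Steady states with a horseshoe

In this section we prove Theorem 1.2. Fix $0<E_1<E_2<E_0$ and let $D_1:=\{U_*\le E_2\}$. Closeness of admissible pairs will mean closeness of the steady states in $C^m(\mathbb R^6)$, and of the potentials in $L^\infty(\mathbb R^3)$ and $C^\infty(D_1)$.

### 3.1 The return map and the proof of Theorem 1.2

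For a symmetric potential $U$ and $\ell\ne0$, the variables $(r,z,v_r,v_z)$ evolve according to the Hamiltonian
$$
H=\tfrac12(v_r^2+v_z^2)+\frac{\ell^2}{2r^2}+U(r,z), \tag{3.1}
$$
whose value is $E$.

We begin with $U=U_*$. Orbits in $\mathbb R^3$ are then planar. Those with energy $E_1$ have total angular momentum $L\in[0,L_c]$, and $L_c$ corresponds to the circular orbit. The function $\varrho^3U_*'(\varrho)$ has positive derivative. Hence, for $0<L<L_c$, the distance to the origin oscillates between two simple turning points. Let $\Theta(L)$ be the angle swept in the orbital plane during one such oscillation. It is a smooth function of $L$.

**Lemma 3.1.** *The function $\Theta$ is not constant on $(0,L_c)$.*

*Proof.* As $L\uparrow L_c$, the formula for small oscillations gives $\Theta(L)\to2\pi\Omega/\kappa$. Here, at the radius of the circular orbit,
$$
\Omega^2=\frac{U_*'}{\varrho}=\frac{4\pi}3\bar\rho_*,\qquad \kappa^2=U_*''+\frac{3U_*'}\varrho=\Omega^2+4\pi\rho_*,
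$$
where $\rho_*=h(U_*)$ and $\bar\rho_*$ is its average over the enclosed ball. Since $h'<0$, we have $0<\rho_*<\bar\rho_*$. Thus $\Omega<\kappa<2\Omega$, and the limit lies in $(\pi,2\pi)$.

As $L\downarrow0$, an orbit started at its apocenter on a fixed ray converges to the straight oscillation through the origin. Along that oscillation all zeros of $x\cdot v$ are simple. The next apocenter therefore converges to the antipode of the first, so $\cos\Theta(L)\to-1$. The two limits are incompatible with $\Theta$ being constant. $\square$

Choose $[L_-,L_+]\subset(0,L_c)$ on which $\Theta'\ne0$, and fix $\ell_1\in(0,L_-)$. We consider (3.1) with $\ell=\ell_1$ and use the section
$$
\{z=0,\ v_z>0,\ H=E_1\}.
$$
It has coordinates $(r,v_r)$ and area form $\omega=dv_r\wedge dr$. When $U=U_*$, on this section
$$
L=L(r,v_r)=r\sqrt{2(E_1-U_*(r))-v_r^2},\qquad v_z=\frac{\sqrt{L^2-\ell_1^2}}r .
$$
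In particular, the flow is transverse to the annulus $\mathcal A:=\{L_-\le L(r,v_r)\le L_+\}$.

Use the polar angle $\tau$ in the orbital plane as time. Then the distance to the origin and the radial velocity evolve by the Hamiltonian flow of the function $L(r,v_r)$, and this flow has period $\Theta(L)$. The orbit returns to the section when $\tau$ has increased by $2\pi$.

Let $(\theta,I)$ be action-angle variables for this flow, with $\omega=dI\wedge d\theta$. We take $\theta\in\mathbb R/\mathbb Z$ such that $\Theta\theta$ is the angle swept since the last pericenter. The return map for $U_*$ is then
$$
P_*(\theta,I)=(\theta+\alpha(I),I),\qquad \alpha=\frac{2\pi}\Theta,\qquad \alpha'\ne0 .
$$
Pick an interior circle $I=I_0$ of $\mathcal A$ with
$$
\alpha(I_0)=\frac pq,\qquad \gcd(p,q)=1,\qquad p\text{ even}.
$$
Such fractions are dense, so this is possible.

For an admissible pair close to $(\phi,U_*)$, the return map $P$ is defined near $\mathcal A$. It is exact symplectic and $C^\infty$-close to $P_*$. By Moser's twist theorem [Mo, He], it has two smooth invariant graphs near two fixed Diophantine circles on opposite sides of $I=I_0$. They bound an invariant annulus $\mathcal A_U\subset\mathcal A$, and $p/q$ lies strictly between their rotation numbers.

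We will use the following classical results.

**Theorem 3.2.** *In (a) and (b), let $P$ be a smooth area preserving twist diffeomorphism of $\mathbb R/\mathbb Z\times[0,1]$ which preserves each boundary circle.*

*(a) (Birkhoff; see [He].) Every homotopically nontrivial invariant circle is a Lipschitz graph over $\mathbb R/\mathbb Z$. The Lipschitz constant of an invariant graph is bounded in terms of the twist and the $C^1$ norms of $P^{\pm1}$.*

*(b) (Angenent [A].) If $P$ has zero topological entropy, then it has a homotopically nontrivial invariant circle of each rotation number strictly between those of the boundary circles.*

*(c) (Katok [K]; see also [KH, Supplement].) Let $\mu$ be an ergodic invariant measure with positive entropy for a smooth diffeomorphism of a closed surface. Then hyperbolic periodic points with transverse homoclinic points accumulate at every point of the support of $\mu$.*

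We call a $P$-invariant Lipschitz graph in $\mathcal A$ with rotation number $p/q$ a *resonant circle*. The main work is in the following statement.

**Proposition 3.3.** *There are admissible pairs arbitrarily close to $(\phi,U_*)$ whose return maps have no resonant circle.*

Let us first see that this suffices.

*Proof of Theorem 1.2.* Take a pair from Proposition 3.3. The annulus $\mathcal A_U$ can be mapped onto $\mathbb R/\mathbb Z\times[0,1]$ by a diffeomorphism which preserves vertical lines and has constant Jacobian. Hence Theorem 3.2(a,b) shows that $P$ has positive topological entropy on $\mathcal A_U$.

By the variational principle, there is an ergodic measure with positive entropy. It gives no mass to the boundary circles. Extend $P|_{\mathcal A_U}$ to a diffeomorphism of the sphere. Theorem 3.2(c) gives a hyperbolic periodic point in the interior of $\mathcal A_U$ with a transverse homoclinic point. The interior is invariant, so the homoclinic orbit also lies there. $\square$

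### 3.2 The first deformation

Let $Q:=P^q$, lifted to the universal cover so that its fixed points are the periodic points of $P$ with rotation number $p/q$. For a symmetric function $w$ and a point $y$ of the section, define
$$
J_w(y):=\int_0^{t_q(y)}w(r(t),z(t))\,dt,
$$
where the integral is taken along the orbit of $y$ up to its $q$-th return. Note that $\|J_w\|_{C^1}\le C\|w\|_{C^1}$.

**Lemma 3.4.** *Let $U_s$ be as in Lemma 2.3, with $w=\partial_sU_s|_{s=0}$, and let $Q_s$ be the corresponding maps. Then for each $y\in\mathcal A$ and each tangent vector $Y$ at $y$,*
$$
\omega\big(\partial_sQ_s(y)|_{s=0},\,DQ_0(y)Y\big)=-dJ_w(y)Y. \tag{3.2}
$$

*Proof.* The left side depends on the family only through $w$, so we may assume $U_s=U+sw$. Let $A(y,s)$ be the integral of $v_r\,dr+v_z\,dz$ along the orbit from $y$ to $Q_s(y)$.

Vary $(y,s)$, integrate by parts, and use Hamilton's equations together with the constraint $H=E_1$. With $\mathbf Q(y,s):=Q_s(y)$, and $J_w$ computed along the orbits of $U_s$, this gives
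$$
dA=\mathbf Q^*(v_r\,dr)-v_r\,dr-J_w\,ds .
$$
Taking the exterior derivative yields $\mathbf Q^*\omega-\omega=dJ_w\wedge ds$. Evaluating on $(\partial_s,Y)$ at $s=0$ gives (3.2). $\square$

**Lemma 3.5.** *There are admissible pairs arbitrarily close to $(\phi,U_*)$ for which $P$ has exactly two periodic orbits with rotation number $p/q$ in $\mathcal A$. One is hyperbolic with positive multipliers, and the other is elliptic.*

*Proof.* Let $V=k(|x|)z^p$ be as in Lemma 2.4(b). We compute $M(\theta):=J_V(\theta,I_0)$ for the potential $U_*$.

Let $L$ and $\Theta=2\pi q/p$ be the values on the circle $I=I_0$. Define the inclination $i\in(0,\frac\pi2)$ by $\cos i=\ell_1/L$. Along the orbit of $(\theta,I_0)$ we have
$$
|x|=\varrho(\tau+\Theta\theta),\qquad z=|x|\sin i\,\sin\tau,\qquad dt=\frac{|x|^2}L\,d\tau ,
$$
where $\varrho$ is even, $\Theta$-periodic, and minimal at $0$. With $a:=k(\varrho)\varrho^{p+2}$, it follows that
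$$
M(\theta)=\frac{\sin^p i}L\int_0^{2\pi q}a(\tau+\Theta\theta)\sin^p\tau\,d\tau .
$$

The frequencies of $a$ are the multiples of $p/q$. The frequencies of $\sin^p\tau$ are the even integers in $[-p,p]$, and the coefficient of $\cos p\tau$ is nonzero. The only common frequencies are $0$ and $\pm p$. Therefore
$$
M(\theta)=c_0+c_1\cos(2\pi q\theta),
$$
where $c_1$ is a nonzero multiple of $\int_0^\Theta a(\tau)\cos p\tau\,d\tau$. Choose $k\ge0$ positive at $\varrho(0)$ and supported in a small neighborhood of this point. Then $a$ is supported near $\Theta\mathbb Z$, where $\cos p\tau>0$. Hence $c_1\ne0$.

By Lemma 2.4(b), there is a family $U_s$ with $U_0=U_*$ and $\partial_sU_s|_{s=0}=V$. Write
$$
Q_s(\theta,I)=\big(\theta+q\alpha(I)-p+sA_s(\theta,I),\ I+sB_s(\theta,I)\big),
$$
where $A_s$ and $B_s$ converge in $C^1$ as $s\to0$. Taking $Y=\partial_\theta$ in (3.2) gives $B_0(\theta,I_0)=-M'(\theta)$.

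Since $\alpha'\ne0$, the first component of the fixed point equation has a unique solution $I=I_s(\theta)$, and $I_s\to I_0$ in $C^1$. For $s\ne0$, the second component becomes $M'(\theta)+o(1)=0$, with the error small in $C^1$. Hence $Q_s$ has exactly $2q$ fixed points in $\mathcal A$ for small $s\ne0$, one near each critical point of $M$. At these points,
$$
2-\operatorname{tr}DQ_s=\det(DQ_s-\mathrm{Id})=s\,q\,\alpha'(I_0)M''(\theta)+o(s).
$$
Thus $q$ of them are hyperbolic with positive eigenvalues and $q$ are elliptic. Each has minimal period $q$ under the return map, so each group is a single orbit. $\square$

### 3.3 Proof of Proposition 3.3

Fix a pair $(F,U)$ from Lemma 3.5. The conclusion of that lemma persists under small changes of $U$, because all the fixed points of $Q$ are nondegenerate. We first describe the possible resonant circles of $P$ and of nearby return maps.

A resonant circle $\Gamma$ contains a fixed point $e$ of $Q$. We claim that $e$ is not elliptic. Let $Y$ be a limit of the unit vectors $(y-e)/|y-e|$ as $y\in\Gamma$ tends to $e$ from the right. The map $Q$ preserves the Lipschitz graph $\Gamma$ and the order of its points. Hence all vectors $DQ(e)^jY$ lie in a cone $\{Y_\theta\ge c|Y|\}$. This is impossible if $DQ(e)$ is conjugate to a nontrivial rotation.

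It follows that $\Gamma$ consists of the hyperbolic orbit and $q$ open arcs, which $P$ permutes transitively. Since $Q$ has no fixed point on these arcs, each is a branch of the unstable manifold of one endpoint and of the stable manifold of the other.

Fix a point $y_-$ of the hyperbolic orbit. Then $\Gamma$ is determined by which of the two unstable branches of $y_-$ it contains. So $P$ has at most two resonant circles. If it has none, we are done.

Otherwise, let $\Gamma$ be a resonant circle of $P$. Let $\mathcal C\subset\Gamma$ be the arc which leaves $y_-$, and let $y_+$ be its other endpoint. For $y\in\mathcal C$, a vector $Y$ tangent to $\mathcal C$ at $y$, and a symmetric $w\in C^1(\bar B)$, define the Melnikov form
$$
\mu_w(y)Y:=\sum_{j\in\mathbb Z}dJ_w(Q^jy)\,DQ^j(y)Y .
$$
The vectors $DQ^j(y)Y$ decay exponentially as $|j|\to\infty$. Hence the series converges, and for fixed $y,Y$ it is a continuous linear functional of $w\in C^1(\bar B)$.

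The following lemma is proved in Section 3.4.

**Lemma 3.6.** *There is $w\in\mathcal W(F,U)$ such that $\mu_w$ does not vanish identically on $\mathcal C$.*

A vector space is not a union of two proper subspaces. We may therefore choose one $w\in\mathcal W(F,U)$ which works for all resonant circles of $P$. Let $U_s$ be the corresponding family from Lemma 2.3, with return maps $P_s$. We claim that $P_s$ has no resonant circle for small $s\ne0$. This will prove the proposition.

Assume instead that $P_{s_n}$ has a resonant circle $\Gamma_n$, where $0\ne s_n\to0$. These graphs are uniformly Lipschitz. After passing to a subsequence, they converge uniformly to a resonant circle $\Gamma$ of $P$. Let $\mathcal C$ and $y_\pm$ be as above, and pick $y_0\in\mathcal C$ and $Y$ with $\mu_w(y_0)Y\ne0$.

Let $y_\pm(s)$ be the continuations of the hyperbolic points. Compact pieces of their invariant manifolds depend on $s$ in a $C^1$ way. At $s=0$, both relevant pieces coincide near $y_0$ with $\mathcal C$, which is transverse to the vertical line through $y_0$. Their continuations thus meet this line at points
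$$
\gamma^-(s)\in W^u(y_-(s)),\qquad \gamma^+(s)\in W^s(y_+(s)),
$$
which are $C^1$ in $s$ and satisfy $\gamma^\pm(0)=y_0$.

Let $y_n$ be the point of $\Gamma_n$ on the same vertical line. For large $n$, the map $Q_{s_n}$ moves $y_n$ along $\Gamma_n$ in the same direction as $Q$ moves $y_0$. Its orbit therefore runs monotonically from $y_-(s_n)$ to $y_+(s_n)$. Since $\Gamma_n\to\Gamma$ uniformly, a number of iterates independent of $n$ takes $y_n$ into a small neighborhood of $y_\pm$, which the orbit then never leaves. So these iterates lie on the local invariant manifolds, and
$$
\gamma^-(s_n)=y_n=\gamma^+(s_n)
$$
for large $n$. In particular,
$$
\partial_s\gamma^+(0)=\partial_s\gamma^-(0). \tag{3.3}
$$

Now set
$$
Y_j:=DQ^j(y_0)Y,\qquad \zeta_j^\pm:=\partial_s\left[Q_s^j(\gamma^\pm(s))\right]_{s=0}.
$$
By the stable manifold theorem with parameters, $\zeta_j^+$ is bounded for $j\ge0$ and $\zeta_j^-$ is bounded for $j\le0$. Since $Q$ preserves $\omega$, (3.2) gives
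$$
\omega(\zeta^\pm_{j+1},Y_{j+1})=\omega(\zeta_j^\pm,Y_j)-dJ_w(Q^jy_0)Y_j .
$$
Sum this over $j\ge0$ for $\zeta^+$ and over $j<0$ for $\zeta^-$. As $Y_j\to0$ in both directions, we obtain
$$
\omega(\zeta_0^+-\zeta_0^-,Y)=\mu_w(y_0)Y\ne0 .
$$
This contradicts (3.3), and the proof is complete. $\square$

### 3.4 Proof of Lemma 3.6

By Lemma 2.4(a) and the continuity of $\mu_w$ in $w$, it suffices to find a symmetric $V\in C_c^\infty(D)$ with $V(0)=0$ and $\mu_V\not\equiv0$.

Let $\pi(y,t)$ be the position $(r,z)$ at time $t$ of the orbit of (3.1) starting from $y\in\mathcal C$. Let $O$ be the projection to the $(r,z)$ plane of the hyperbolic periodic orbit. A bar will denote reflection in the line $z=0$. The set $O\cup\bar O$ is compact and has measure zero.

The image of $\pi:\mathcal C\times\mathbb R\to\mathbb R^2$ has nonempty interior. Indeed, $\Gamma$ is a simple closed curve in the $(r,v_r)$ plane, so $r$ is not constant on all of the arcs $P^j\mathcal C$. At a point of such an arc where $dr\ne0$, we also have $\dot z=v_z>0$. Thus $\pi$ has rank two somewhere.

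By Sard's theorem, there is a point $b\notin O\cup\bar O$ in the image of $\pi$ such that both $b$ and $\bar b$ are regular values.

Let $\mathcal C_0\subset\mathcal C$ be the compact arc between some point and its image under $Q$. Every orbit through $\mathcal C$ meets $\mathcal C_0$. Moreover, $\pi(y,t)$ approaches $O$ as $|t|\to\infty$, uniformly in $y\in\mathcal C_0$. Therefore
$$
\{(y,t)\in\mathcal C_0\times\mathbb R:\ \pi(y,t)\in\{b,\bar b\}\}
$$
is compact and discrete, hence finite. So there are $y',y''\in\mathcal C_0$ such that the orbit of $y'$ passes through $b$, while the orbit of $y''$ stays at a positive distance from $b$ and $\bar b$.

Choose a smooth symmetric $V\ge0$ which is positive at $b$ and supported near $b$ and $\bar b$. We take its support so small that it misses $O$ and the orbit of $y''$. At $b$ we have $r>0$ and $U\le E_1<E_0$. We may thus also assume that $V\in C_c^\infty(D)$ and $V(0)=0$.

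The function
$$
\mathcal M(y):=\int_{\mathbb R}V(\pi(y,t))\,dt=\sum_{j\in\mathbb Z}J_V(Q^jy)
$$
is a locally finite sum on $\mathcal C$, and $d\mathcal M=\mu_V$. Since $\mathcal M(y')>0=\mathcal M(y'')$, we conclude that $\mu_V\not\equiv0$. $\square$

## 4 Exponential growth of the gradient

In this section we prove Theorem 1.1. Let $f_1=F(E,\ell)$ be the steady state constructed above, with $\delta/2$ in place of $\delta$. Let $\Phi_t$ be its characteristic flow on $\mathbb R^6$, and let
$$
K:=\{(x,v):\ E\le E_2\}.
$$
This set is compact and invariant. Both $f_1$ and the flow are smooth near $K$, and $\min_Kf_1>0$.

### 4.1 Perturbations which carry no density

**Lemma 4.1.** *Let $g\in C_c^\infty(\mathbb R^6)$ be supported in $K\cap\{\ell\ne0\}$. Assume that $g$ depends only on $(r,z,v_r,v_z,\ell)$, is odd in $\ell$, and satisfies $|g|\le1$. If $0<\varepsilon\le\min_Kf_1$, then*
$$
f(t):=f_1+\varepsilon\,g\circ\Phi_{-t} \tag{4.1}
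$$
*is a nonnegative solution of (1.1) with the same support as $f_1$.*

*Proof.* The quantity $\ell$ is conserved, and (3.1) depends on it only through $\ell^2$. Hence $g\circ\Phi_{-t}$ is again a function of $(r,z,v_r,v_z,\ell)$ which is odd in $\ell$. It is then odd in $v_\vartheta$, so its integral in $v$ vanishes for every $x$.

Thus $f(t)$ has the same density and the same potential as $f_1$. It is constant along the characteristics of this potential, so it solves (1.1). The remaining claims hold because $g\circ\Phi_{-t}$ is supported in $K$. $\square$

### 4.2 The growth estimate

Let $P_{E,\ell}$ be the return map of (3.1) at the level $(E,\ell)$, in the coordinates $(r,v_r)$. It depends smoothly on $(E,\ell)$ near $(E_1,\ell_1)$.

By the Birkhoff–Smale theorem [KH, Section 6.5], some inverse iterate $S=P_{E_1,\ell_1}^{-N}$ has a hyperbolic horseshoe. This means that there is a rectangle, with smooth coordinates $(\xi,\eta)\in[0,1]^2$, containing two disjoint closed strips $\mathcal R_0,\mathcal R_1$ which $S$ stretches across it in the $\xi$ direction. We need two standard consequences.

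**(H1)** For each $\eta$ and each sequence $(i_j)_{j\ge0}$ in $\{0,1\}$, there is $\xi$ such that $S^j(\xi,\eta)\in\mathcal R_{i_j}$ for all $j\ge0$. The values of $\xi$ with prescribed symbols $i_0,\dots,i_{n-1}$ form an interval, and these $2^n$ intervals are disjoint.

**(H2)** Each $\mathcal R_i$ contains a fixed point $e_i$ of $S$. If $S^jy\in\mathcal R_i$ for all $|j|\le n$, then $|y-e_i|\le Ce^{-cn}$.

After replacing $S$ by a power and choosing two of its strips, we may assume that $e_0$ and $e_1$ lie on different periodic orbits $O_0,O_1$ of (3.1).

Horseshoes are stable under $C^1$-small perturbations. Hence (H1) and (H2) hold, with the same rectangle and uniform constants, for $S=P_{E,\ell}^{-N}$ and all $(E,\ell)$ in a small closed disk $\Pi$ around $(E_1,\ell_1)$. The strips and the fixed points depend continuously on $(E,\ell)$. Let $T$ be an upper bound for the time taken by one application of $S$.

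In the variables $(r,z,v_r,v_z,\ell)$, the orbits $O_0$ and $O_1$ are disjoint compact subsets of $\{\ell>0,\ E<E_2\}$. We can therefore choose $g$ as in Lemma 4.1 with
$$
g=0\text{ on }\mathcal U_0,\qquad g=1\text{ on }\mathcal U_1,
$$
where $\mathcal U_i$ is a neighborhood of $O_i$ in these variables. Define $f$ by (4.1). If $\varepsilon$ is small, then (1.2) holds. The smoothness claims in Theorem 1.1 follow from Section 2, so only (1.3) remains.

Shrink $\Pi$ if necessary. By (H2), there is then an integer $n_0$ with the following property. If $(E,\ell)\in\Pi$ and $S^jy\in\mathcal R_i$ for all $j\ge n$, then
$$
\text{the orbit of }y\text{ lies in }\mathcal U_i\text{ at time }-t,\text{ for all }t\ge(n+n_0)T. \tag{4.2}
$$

Next we introduce coordinates on a piece of $K$. Start from the point of the section with coordinates $(\xi,\eta)$, integrals $(E,\ell)$, and azimuth $0$. Apply $\Phi_{t'}$, and then rotate by the angle $\vartheta$ about the $z$-axis. Call the result $\Psi(\xi,\eta,E,\ell,t',\vartheta)$. Since $v_z>0$ on the section, for small $t_0>0$ the map $\Psi$ is a diffeomorphism from
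$$
[0,1]^2\times\Pi\times[0,t_0]\times[0,1]
$$
onto a compact subset of $K$.

Given a large $t$, let
$$
n:=\left\lfloor\frac{t-t_0}T\right\rfloor-n_0 .
$$
Fix $(\eta,E,\ell,t',\vartheta)$ and consider the function
$$
\xi\mapsto g\big(\Phi_{-t}\Psi(\xi,\eta,E,\ell,t',\vartheta)\big).
$$
Each of the $2^n$ intervals in (H1) contains a point whose symbols $i_j$ with $j\ge n$ all equal $0$. It also contains a point for which they all equal $1$. Since $t-t'\ge(n+n_0)T$, (4.2) shows that our function takes both values $0$ and $1$ on each of these intervals. Hence
$$
\int_0^1\left|\partial_\xi\,(g\circ\Phi_{-t}\circ\Psi)\right|d\xi\ge2^n .
$$

Integrate this in the remaining five variables. The derivatives of $\Psi$ and $\Psi^{-1}$ are bounded, so
$$
\int_K|\nabla(g\circ\Phi_{-t})|\,dx\,dv\ge c\,2^n\ge c\,2^{t/T}.
$$
It follows that
$$
\int_K|\nabla f(t)|\,dx\,dv\ge c\,\varepsilon\,2^{t/T}-\int_K|\nabla f_1|\,dx\,dv .
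$$
This yields (1.3) with $\lambda=T^{-1}\log2$, and Theorem 1.1 is proved. $\square$

**Remark.** Since $\nabla^2U$ is bounded, Gronwall's inequality gives $\|\nabla f(t)\|_{L^\infty(K)}\le Ce^{Ct}$. The growth of these solutions is therefore exactly exponential, in $L^p(K)$ for every $1\le p\le\infty$.
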